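\documentclass[10pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\wt}{\operatorname{wt}}
\newcommand{\re}{\operatorname{Re}}

\title{An open set of non-displaceable Lagrangian tori in a ruled surface}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}

\begin{abstract}
We consider a symplectic $S^2$-bundle of small volume over a closed surface of genus at least two, and construct an open subset foliated by Lagrangian tori, each of which is non-displaceable. The tori are fibered over immersed curves. Their disk potentials have no critical points, so their Floer cohomology vanishes. This answers a question of Schultz within the class of projective bundles.
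\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
A Lagrangian is \emph{non-displaceable} if it meets each of its images under Hamiltonian diffeomorphisms. How much of a closed symplectic manifold can be filled by pairwise disjoint Lagrangians of this kind? In the absence of holomorphic disks they can fill all of it, as the linear tori in $T^{2n}$ do. In uniruled manifolds disks are present, and one normally proves non-displaceability by finding a critical point of the disk potential. In the known examples this requires the areas of several disks to coincide, so the continuous families obtained, such as those of \cite{FOOO2,Vi}, have positive codimension. Wilson and Woodward \cite{WW} found open sets of non-displaceable tori in toric \emph{orbifolds}; see also \cite{CP}. In his study of fibered Lagrangians in projective bundles, Schultz \cite[Section 1]{Sc} asks whether an open set can occur in the compact smooth case.

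We show that it does occur, in a $\mathbb P^1$-bundle over a curve.

\begin{theorem}\label{open}
Let $(X,\omega)$ be a symplectic $S^2$-bundle over a closed surface of genus $g\ge2$, scaled so that the fiber has area $1$. If $\int_X\omega^2/2\le10^{-4}$, then $X$ contains a non-empty open set fibered by non-displaceable Lagrangian tori. Each of these tori has vanishing Floer cohomology.
\end{theorem}

For example, the theorem applies to $S^2\times\Sigma_g$ with areas $1$ and $10^{-4}$. We have not tried to optimize any constant. As far as we know, these are the first open sets of this kind in a closed uniruled manifold. The theorem does not settle the question for toric or rational manifolds; see \cite{Sm} for displacement results in toric surfaces.

The nearest earlier results are those of Mak--Smith \cite{MS} and Polterovich--Shelukhin \cite{PS}, on non-displaceable \emph{unions} of displaceable tori in $S^2\times S^2$ with one small factor. They use a critical point of a potential on a symmetric product, and their tori are products with the equator of the small factor. Our Lagrangians are connected, and no equation between areas is required.

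To describe the tori, let $\Sigma$ have genus $g$ and area $V$. Let $O(2)\subset SO(3)$ be the stabilizer of the vertical axis of the round sphere of area $1$.

\begin{definition}
A \emph{flat ruled surface} $X\to\Sigma$ is the sphere bundle associated to a homomorphism $\pi_1(\Sigma)\to O(2)$ whose image is not contained in $SO(2)$, with the symplectic form that is locally the product form.
\end{definition}

The two poles define a connected double cover $C\to\Sigma$, with deck transformation $\iota$. Over $C$ there is a parallel field of disks of area $B=\frac12-\eta$ centered at the north pole. For a simple closed curve $\gamma_0\subset C$, let $L(\gamma_0,\eta)\subset X$ be the image of the union of their boundaries over $\gamma_0$. This is an embedded Lagrangian torus. Over a double point of the image of $\gamma_0$ in $\Sigma$ it meets the fiber in two circles, one in each hemisphere.

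\begin{definition}
A simple closed curve $\gamma_0\subset C$ is \emph{admissible} if it separates $C$ and every non-contractible simple closed curve $\alpha$ with $i(\alpha,\gamma_0)=0$ has $i(\alpha,\iota\gamma_0)\ge5$. Here $i$ is the geometric intersection number.
\end{definition}

\begin{theorem}\label{main}
Let $X$ be a flat ruled surface with $V\le10^{-4}$, let $\gamma_0$ be admissible, and let $0<\eta\le10^{-7}/g$. Then $L=L(\gamma_0,\eta)$ meets $\phi(L)$ for every symplectomorphism $\phi$ of $X$ homotopic to the identity.
\end{theorem}

\subsection{Floer theoretic ingredients}
Suppose that $L'=\phi(L)$ misses $L$. After stretching the neck along both tori, the ruling of $X$ by holomorphic spheres presents each torus, up to a small error, as a parallel family of disks over an immersed curve. At a crossing of these curves the two disks are disjoint. Since $B$ is almost $\frac12$, each disk then determines the other up to an error $2\eta$ in Floer theory truncated at energy $\frac13$.

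The curve of $L$ cuts the base into polygons. Each polygon has a Floer theoretic weight, which is almost non-negative, and the weights add up to the small number $2V$. This forces the two curves to lift to disjoint parallel curves in $C$. The total weight on one side of a curve is independent of the almost complex structure, up to a small error, and it is monotone across the annulus between the two curves. Changing the flux of $L'$ slightly then gives a contradiction.

Several ingredients come from earlier work. Stretching a ruling along a torus follows Dimitroglou Rizell--Goodman--Ivrii \cite{DGI}, who also predict the immersed curve in the remark after their Theorem D. Several tori are treated in \cite{CD}. Floer theory below the bubbling energy goes back to Chekanov \cite{Ch}, and the use of curvature to control sections to Akveld--Salamon \cite{AS} among others. Our distance between disks is modeled on the filtered continuation elements of Kislev--Shelukhin \cite{KS}. Lemma \ref{close} is a one-sided form of the spectral bounds in \cite{BC,Sh}, and its proof uses an idea from \cite{Sh}.

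\subsection{Outline}
Section \ref{flat} constructs admissible curves and fixes notation. Section \ref{fiber} treats Floer theory in one fiber. Section \ref{invariants} defines the weights and proves their monotonicity. Section \ref{compactness} analyzes the stretched rulings. We prove Theorem \ref{main} in Section \ref{proof} and Theorem \ref{open} in Section \ref{applications}.

\section{Flat symplectic fibrations}\label{flat}
The following argument is standard in the study of the curve complex, cf.\ \cite{He}. See \cite{FLP} for the facts used.

\begin{lemma}\label{curve}
Admissible curves exist.
\end{lemma}
\begin{proof}
The genus of $C$ is $2g-1\ge3$, so $\iota$ acts non-trivially on the space of projective measured laminations. The mapping class group acts minimally on this space. Hence there is a pseudo-Anosov map $f$ whose attracting lamination $\ell$ is not fixed by $\iota$. Take an essential separating curve $\gamma$. If no $f^k\gamma$ is admissible, there are essential curves $\alpha_k$ with $i(\alpha_k,f^k\gamma)=0$ and $i(\alpha_k,\iota f^k\gamma)\le4$. A projective limit of the $\alpha_k$ has zero intersection with both $\ell$ and $\iota\ell$. These laminations are filling and uniquely ergodic, so the limit is projectively equal to both, a contradiction.
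\end{proof}

From now on the hypotheses of Theorem \ref{main} are in force. Orient $\gamma_0$ and let $a$ be the area of the part of $C$ to its left. Put
\[
\epsilon=10^{-4},\qquad K=100g,\qquad\text{so that}\quad V\le\epsilon,\quad 6K\eta\le\epsilon .
\]
The letter $\delta$ denotes a number in $(0,\eta/100)$, to be fixed in Section \ref{proof}.

The holonomy over $C$ is abelian and $\gamma_0$ is null-homologous, so the holonomy along $\gamma_0$ is trivial. A neighborhood $U=\{\|p\|<r_0\}$ of $L$ therefore has coordinates $p_1,p_2\in\R$ and $\theta_1,\theta_2\in\R/\Z$ with
\[
\omega=d\lambda,\qquad\lambda=p_1\,d\theta_1+p_2\,d\theta_2,
\]
in which $(p_2,\theta_2)$ is constant along fibers. The $\theta_1$-circles of $L$ are its \emph{meridians}. They bound disks of area $B$ and Maslov index $2$ on the side $p_1<0$. A loop in $L$ is contractible in $X$ only if it is a multiple of a meridian.

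A \emph{ruling} is a fibration $X\to\Sigma$ by symplectic spheres that is homotopic to the flat one. Since $\pi_2(X)$ is generated by the fiber class, for every tame almost complex structure $J$ the $J$-spheres in this class are the fibers of a ruling, which depends smoothly on $J$ \cite{Mc}. We always pull rulings back to $C$, and write $\tau_\alpha$ for symplectic parallel transport along a path $\alpha$.

\section{Floer theory in a single fiber}\label{fiber}
In this section a \emph{disk} is a closed embedded disk of area $B$ in a sphere of area $1$. A \emph{path} of disks is an isotopy $D_t$ together with functions $h_t$ on $\partial D_t$ that are the restrictions of a generating Hamiltonian.

\subsection{Truncated Floer cohomology}
Let $\Lambda$ be the Novikov ring over $\mathbb F_2$, with variable $T$, non-negative real exponents, maximal ideal $\Lambda_+$ and valuation $v$. Let $M(D,D')$ be the even part of the Floer cohomology of $(\partial D,\partial D')$ over $\Lambda/T^{1/3}$, with curves weighted by their energy. To avoid transversality assumptions we take the direct limit over negative perturbing Hamiltonians increasing to zero. Every bubble has area at least $B>\frac13$, so bubbling plays no role. We use the following standard properties; see \cite{FOOO1,KS} for the constructions.

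\smallskip\noindent
(F1) There is an associative $\Lambda$-bilinear composition, and area preserving diffeomorphisms act on the whole structure. If $\partial D\cap\partial D'=\emptyset$ then $M(D,D')=0$. We have $M(D,D)=\Lambda_+/T^{1/3}\Lambda_+$, and its elements act as scalars.

\smallskip\noindent
(F2) A path $P$ with $h\ge0$ has a continuation element $\kappa(P)\in M(D_0,D_1)$. Concatenation corresponds to composition, and the trivial path gives the identity. Adding to $h_t$ a non-negative function of $t$ with integral $b$ multiplies $\kappa(P)$ by $T^b$. The element $\kappa(P)$ is invariant under homotopies through non-negative paths that fix the ends and the action. If $\psi$ is generated by a non-negative Hamiltonian on the sphere, the resulting elements $\kappa_D\in M(D,\psi D)$ satisfy $\kappa_{D'}\,x=\psi(x)\,\kappa_D$ for $x\in M(D,D')$.

\smallskip\noindent
(F3) For a loop $P$, choose a capped loop of points on the circles $\partial D_t$, and let $\Theta(P)$ be its action minus $B/2$ times its Maslov index. This is well defined modulo $1-2B=2\eta$. Thus the circles are monotone modulo $2\eta$, and a path $P$ from $D$ to $D'$ gives $M(D,D')$ the usual grading by action, with values in $\R/2\eta\Z$. Degrees add under composition, $T^b$ raises the degree by $b$, and $\kappa(P)$ has degree zero. For a loop $P$, a non-zero scalar of degree zero has valuation congruent to $\Theta(P)$.

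\smallskip
Strictly speaking, only $T^\nu\kappa(P)$ is defined, for every $\nu>0$. We suppress $\nu$, which can be sent to zero in every formula below.

\subsection{Defects and arrows}
For $x\in M(D,D')$ define its \emph{defect}, and the \emph{distance} between the disks, by
\[
|x|=\inf_{y\in M(D',D)}v(yx),\qquad d(D,D')=\inf_x|x|,
\]
where $v(0)=\infty$. Disjoint disks are at infinite distance.

\begin{lemma}\label{defect}
If $v(yx)<\frac16$, then $v(xy)=v(yx)$. If $x\in M(D,D')$ and $z\in M(D',D'')$, and one of $|zx|$ and $|x|+|z|$ is less than $\frac16$, then
\[
\max(|x|,|z|)\le|zx|\le|x|+|z|.
\]
In the range $|x|+|z|<\frac1{25}$, the number $|zx|-|x|$ is independent of $x$, and $|zx|-|z|$ is independent of $z$.
\end{lemma}
\begin{proof}
Both $xy$ and $yx$ are scalars, and computing $yxyx$ in two ways gives $(xy)(yx)=(yx)^2$. This proves the first claim, and the inequalities follow from it and the definition.

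If $x,x',y,y'$ have defects less than $\frac1{25}$, then $(y'x')(yx)=(x'y)(y'x)$ gives
$v(y'x')+v(yx)=v(yx')+v(y'x)$. Taking the infimum over $y'$ and then over $x'$ yields
\[
v(yx)=|x|+|y|-d(D,D').
\]
Hence $|zx|=\inf_uv(uzx)=|x|-d(D,D')+\inf_u|uz|$. The claim about $z$ is symmetric.
\end{proof}

In particular $d$ is symmetric and satisfies the triangle inequality at the scales we use. An \emph{arrow} from $D$ to $D'$ is a formal expression $T^{-b}x$ with $b\in\R$ and $|x|<\frac1{25}$. Two arrows are identified if they have the same \emph{level} $|x|-b$. By Lemma \ref{defect}, arrows can be composed along any chain of disks of total length less than $\frac1{25}$. Every arrow has an inverse, and an arrow from a disk to itself is just a real number.

A path with $\int\max|h_t|\,dt=b\le\delta$ defines an arrow $T^{-b}x$, where $x$ is the continuation element for $h_t+\max|h_t|$. By (F2), the reversed path gives the inverse arrow, and $|x|\le2\delta$. Composing with the arrows of small isotopies shows that small defects, distances and levels vary continuously in smooth families.

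\begin{lemma}\label{close}
If $D$ and $D'$ are disjoint from a third disk $D''$, then $d(D,D')\le2\eta$.
\end{lemma}
\begin{proof}
We may assume that $\partial D$ and $\partial D'$ are transverse. Replace $D''$ by a disk of area $B-2\eta$. In the resulting sphere both circles are equators, so their Floer cohomology $HF$ is defined over $\Lambda$. A holomorphic polygon covers the new disk with a constant multiplicity $j\ge0$, and has energy at least $j(B-2\eta)$. As $B-2\eta>\frac13$, the theory modulo $T^{1/3}$ is unchanged.

Weight each polygon by $t^j$ and differentiate the Floer differential at $t=1$. This induces a derivation $\Delta$ on cohomology, whose values are divisible by $T^{B-2\eta}$. The module $HF(D,D)$ is free on $1$ and an odd class $u$. Exactly one hemisphere contains the new disk, so $\Delta u=T^B$.

Let $x$ generate the free part of $HF^{\rm even}(D,D')$. Over the Novikov field, $x$ is a multiple of the continuation class of an isotopy supported away from $D''$. That class is defined for all $t$, so $\Delta x$ is torsion. Poincar\'e duality gives an odd class $z\in HF(D',D)$ with $zx=u$. Therefore $T^B=\Delta(zx)=(\Delta z)x$. Writing $\Delta z=T^{B-2\eta}y$, we get $yx=T^{2\eta}$.
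\end{proof}

\section{Floer invariants of a fibered torus}\label{invariants}
Fix a ruling.

\subsection{Polygons}
A \emph{polygon} $\Pi$ is a piecewise smooth map from a closed $2$-cell to $C$ that embeds the interior. Choose a base point on $\partial\Pi$ and sweep $\Pi$ monotonically by based loops $\alpha_s(t)$. By the curvature identity, their holonomies form a Hamiltonian isotopy, generated by the integral of $\omega(\partial_s^\sharp,\partial_t^\sharp)$ along horizontal lifts. This has a constant sign because $\omega$ is symplectic. We traverse $\partial\Pi$ in the direction that makes it non-negative. For a disk $D$ over the base point we obtain
\[
\kappa(\Pi)\in M(D,\tau_{\partial\Pi}D).
\]
Any two sweeps are homotopic through sweeps, so this element is independent of the sweep. Moving the base point along $\partial\Pi$ transports it. By naturality in (F2), replacing $D$ by $D'$ changes a small defect $|\kappa(\Pi)|$ by at most $d(D,D')$.

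Suppose that an arc from the base point, ending on $\partial\Pi$ or on itself, cuts $\Pi$ into $\Pi_1$ and $\Pi_2$. Sweeping the pieces in turn gives $\kappa(\Pi)=\tau_{\partial\Pi_1}(\kappa(\Pi_2))\,\kappa(\Pi_1)$ for a suitable numbering. In the range of Lemma \ref{defect}, therefore,
\begin{equation}\label{cut}
\max_i|\kappa(\Pi_i)|\le|\kappa(\Pi)|\le|\kappa(\Pi_1)|+|\kappa(\Pi_2)|.
\end{equation}

Now suppose that each corner $q$ of $\Pi$ carries a disk $D_q$, and each side $e$ from $q$ to $q'$ carries an arrow from $\tau_eD_q$ to $D_{q'}$. If $|\kappa(\Pi)|$ and the sum of the distances along the sides are less than $\frac1{100}$, we can compose $\kappa(\Pi)$ with these arrows. The result is a real number, the \emph{weight} $\wt(\Pi)$. By naturality it does not depend on the initial corner. It is additive under cutting if the two sides of the cut carry inverse arrows. If the arrows are written as $T^{-b_e}x_e$, Lemma \ref{defect} gives
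\begin{equation}\label{lower}
|\kappa(\Pi)|\le\wt(\Pi)+\sum_eb_e .
\end{equation}

\subsection{Tracks and frames}
A field of disks along a path in $C$ is \emph{$\delta$-parallel} if its motion relative to parallel transport is equipped with generating functions satisfying $\int\max|h_t|\,dt\le\delta$. It gives an arrow along each subpath.

\begin{definition}
A \emph{track} is an immersed closed curve $\gamma\subset C$ homotopic to $\gamma_0$, with a $\delta$-parallel field of disks satisfying the \emph{crossing condition}: the disks at two distinct parameters over the same point of $\Sigma$ are disjoint. Several tracks or paths are \emph{compatible} if they satisfy this condition jointly.
\end{definition}

Since $3B>1$, compatible tracks have no triple points in $\Sigma$. We only consider tracks whose image in $\Sigma$ has finitely many double points, at most one of which is a tangency.

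Let $N\subset C$ be an embedded graph made of pieces of compatible tracks and $\delta$-parallel paths. A \emph{bridge} is an embedded arc of $\iota\gamma$, for one of the tracks $\gamma$, that meets $N$ exactly at its ends and does so transversely. A bridge carries a $\delta$-parallel disk, which at each end is disjoint from the disk of $N$. By Lemma \ref{close}, the two disks of $N$ at its ends have distance at most $2\eta+2\delta<3\eta$ after transport along the bridge.

A \emph{frame} on $N$ is a connected graph with at most $K$ edges, consisting of $N$ and of bridges with disjoint interiors, whose faces are all polygons. The edges in $N$ carry the arrows of their fields. On each bridge we choose any arrow between the two disks of $N$, and use its inverse in the opposite direction. If $Y$ is a union of faces with $\partial Y\subset N$, the sum $\wt(Y)$ of their weights, when defined, is independent of these choices.

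To \emph{prune} a frame is to delete, one at a time, bridges that separate different faces, until none is left. The graphs $N$ below have $\chi(N)\le1$ and at most three complementary regions. By Euler's formula a pruned frame has at most $4g$ bridges, so all the frames that we construct respect the bound $K$.

\begin{lemma}\label{exist}
A simple track $\gamma$ has a frame.
\end{lemma}
\begin{proof}
The curve $\gamma$ is isotopic to $\gamma_0$, so by admissibility $\gamma\cup\iota\gamma$ cuts $C$ into cells. Discard the arcs of $\iota\gamma\setminus\gamma$ that end at a tangency; there are at most four. If a complementary region is now not a cell, it contains an essential simple closed curve crossing each discarded arc at most once. This contradicts admissibility. Now prune.
\end{proof}

\begin{lemma}\label{congruence}
Let $Y$ be a union of faces with $\partial Y\subset N$, or a polygon with $\delta$-parallel sides, whose weight is defined. Let $z$ be a section over $Y$ that lies on the circles over $\partial Y$, at points where $h_t=0$. If $\mu(z)$ is its vertical Maslov index, then
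\[
\wt(Y)\equiv\omega(z)-\tfrac B2\mu(z)\pmod{2\eta}.
\]
\end{lemma}
\begin{proof}
Along each bridge choose any path of disks joining the two ends. Taking homogeneous components, choose an arrow of degree zero for this path. Adding a fiber to $z$ changes the right side by $2\eta$, so we may assume that $z$ lies on the circles over all edges. By (F3) and Stokes' theorem, the congruence holds for each face up to the integrals of $h_t(z)$ along its sides. These cancel on interior edges and vanish on $\partial Y$.
\end{proof}

\subsection{Tightness}
\begin{definition}
A frame is \emph{tight} if $|\kappa(\Pi)|<\frac1{100}$ at every corner of every face, and $\wt(C)=2V$.
\end{definition}

This condition improves itself. On each edge, the two inverse arrows can be written with exponents $b_e$ whose sum is at most $3\eta$. Summing \eqref{lower} over the faces of a tight frame therefore gives
\begin{equation}\label{improve}
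\sum_\Pi|\kappa(\Pi)|\le2V+3K\eta\le3\epsilon
\end{equation}
for any choice of corners.

\begin{lemma}\label{move}
Suppose that one frame is obtained from another by adding an edge across a face. If either is tight, so is the other, and every union of old faces has the same weight in both.
\end{lemma}
\begin{proof}
The distances around a face add up to at most $6K\eta\le\epsilon$. By \eqref{cut} and \eqref{improve}, all the defects $|\kappa(\Pi)|$ in the other frame are at most $10\epsilon<\frac1{100}$. Weights are additive.
\end{proof}

Two pruned frames on a simple track have a common refinement. We may thus call a track $\gamma$ \emph{tight} if it is simple and its frames are tight. For such a track define
\[
\Phi(\gamma)=\wt(\text{the part of $C$ to the left of }\gamma).
\]

\begin{lemma}\label{chord}
Consider a tight frame on $N$ and an arc that starts on $N$, runs inside one face, and is embedded until it ends on $N$ or on itself. Extend the initial disk to a $\delta$-parallel field along the arc. Then the final disk meets the disk already present at the end point.
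\end{lemma}
\begin{proof}
By \eqref{cut} and \eqref{improve}, the arc cuts off a polygon with $|\kappa|\le4\epsilon$. The holonomy of this polygon therefore moves the disk by a distance at most $4\epsilon$. The distances along the boundary of the face add up to at most $\epsilon$. So the two disks in question have distance at most $5\epsilon+4\delta$, which is finite.
\end{proof}

\begin{proposition}\label{deform}
Consider a smooth family, for $s\in[0,1]$, of cohomologous symplectic forms, rulings and tracks $\gamma^s$. If $\gamma^0$ is tight, then every $\gamma^s$ is tight and $\Phi(\gamma^s)$ is continuous.
\end{proposition}
\begin{proof}
Near a parameter where $\gamma^s$ is simple, a frame from Lemma \ref{exist} persists. On such an interval tightness is an open and closed condition. Indeed, the defects vary continuously and satisfy \eqref{improve}, while $\wt(C)$ is continuous and is constant modulo $2\eta$ by Lemma \ref{congruence}. The function $\Phi$ is continuous there as well.

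Suppose that $\gamma^s$ first fails to be simple at $s_0$. It then has a self-tangency, at which the two disks are disjoint. There are no triple points, so $\iota\gamma^{s_0}$ avoids this point. For $s$ slightly less than $s_0$, a short arc between the two branches lies in a face, and transport along it keeps the disks disjoint. This contradicts Lemma \ref{chord}.
\end{proof}

\begin{proposition}\label{compare}
Let $\gamma,\gamma'$ be compatible tracks in general position, with $\gamma$ tight. Then $\gamma'$ is tight and disjoint from $\gamma$, so that the two curves bound an annulus $A$. Name them so that $A$ lies to the right of $\gamma$. Then
\[
\Phi(\gamma')-\Phi(\gamma)\ge-2\delta .
\]
If an embedded arc across $A$, in general position, carries a compatible $\delta$-parallel field joining the disks of $\gamma$ and $\gamma'$, then $\Phi(\gamma')-\Phi(\gamma)$ is the weight of $A$ cut along this arc.
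\end{proposition}
\begin{proof}
Since $i(\gamma_0,\iota\gamma_0)>0$, some frame on $\gamma$ has a bridge meeting $\gamma'$. Make an intersection point a vertex and follow $\gamma'$ from it. Suppose that we have a tight frame on $N=\gamma\cup\gamma'|_{[0,t]}$, with bridges in $\iota\gamma$. Continue along $\gamma'$ until it first meets the frame or itself. By Lemma \ref{chord} and the crossing condition, it cannot meet $N$ or itself, except by closing up at its initial parameter. So it reaches a bridge or closes up. Add the new piece as an edge and prune. By Lemma \ref{move} the frame stays tight. After finitely many steps we find that $\gamma\cup\gamma'$ is embedded and has a tight frame.

Now that $\gamma\cup\gamma'$ is known to be embedded, the same construction with the roles exchanged needs no tightness assumption. It connects a frame on $\gamma'$ to a frame on $\gamma\cup\gamma'$ with bridges in $\iota\gamma'$. As $\iota\gamma$ and $\iota\gamma'$ are disjoint, the two frames on $\gamma\cup\gamma'$ have a common refinement. Lemma \ref{move}, applied along the whole chain, shows that $\gamma'$ is tight and that $\Phi(\gamma')-\Phi(\gamma)=\wt(A)$. Adding the given arc across $A$ piece by piece in the same way, and pruning, proves the last assertion.

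For the inequality, take a pruned frame on $\gamma\cup\gamma'$. Then $A$ is a single face $\Pi$, cut along one bridge $e$. Let $D,D'$ be the disks at the ends of $e$, and take as its arrow some $x\in M(\tau_eD,D')$ of small defect. Compose $\kappa(\Pi)$ with the arrows on the three sides of $\Pi$ other than the side carrying $x^{-1}$. The result is $T^{-b}z$, where $z\in M(\tau_eD,D')$ and $b\le2\delta$ comes from the two tracks. By the definition of the weight, this arrow equals $T^{\wt(A)}x$. Hence
\[
|x|+\wt(A)=|z|-b\ge d(\tau_eD,D')-2\delta .
\]
Now let $|x|$ tend to $d(\tau_eD,D')$.
\end{proof}

\section{Compactness results}\label{compactness}
Suppose from now on that $L'=\phi(L)$ is disjoint from $L$. Shrink $U$ so that $U$ and $U'=\phi(U)$ have disjoint closures, and carry the coordinates over to $U'$. Choose a smooth positive function $f$ with $f(r)=1$ for $r\le10$ and $f(r)=r$ for $r\ge20$. As in \cite{DGI}, for $\rho\le\rho_0=r_0/100$ put
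\[
J_\rho\,\partial_{\theta_i}=-\rho f(\|p\|/\rho)\,\partial_{p_i}.
\]
Letting $\rho\to0$ stretches the neck. On $\{\|p\|\le10\rho\}$ we have holomorphic coordinates
\[
\zeta=p_1/\rho+i\theta_1,\qquad w=p_2/\rho+i\theta_2 .
\]
On any $J_\rho$-holomorphic curve, each map $(p_i,\theta_i)$ is constant or open with positive local degrees. In particular $p_i$ obeys the maximum principle.

Define a path $\mathcal J_\rho$ of tame almost complex structures, all equal to $J_\rho$ on $U$, in two stages. The first stage is independent of $\rho$ outside $U$. It goes from a structure for which the flat fibers are holomorphic to one that equals $J_{\rho_0}$ on $U'$. In the second stage the parameter on $U'$ decreases from $\rho_0$ to $\rho$. Denote the end point by $J^*_\rho$.

Let $\rho_n\to0$ and $J_n\in\mathcal J_{\rho_n}$. After passing to a subsequence, the $J_n$ stretch the neck along $\mathcal L=L$ or $\mathcal L=L\cup L'$, and converge on $X\setminus\mathcal L$. By the compactness theorem \cite{BEHWZ,CM}, every sequence of $J_n$-fibers has a subsequence converging to a holomorphic building of genus zero. Its \emph{top level} lies in $X\setminus\mathcal L$, and its ends are asymptotic to closed geodesics of $\mathcal L$. These geodesics are limits of loops in spheres, so they are multiples of meridians. The ends thus approach $\mathcal L$ tangentially to the positive or negative $p_1$-axis. Call them \emph{right} and \emph{left} ends respectively.

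\subsection{Limits of fibers}
\begin{lemma}\label{limit}
\textup{(a)} Every non-constant component in $T^*L$ covers a cylinder on which $(p_2,\theta_2)$ is constant.

\textup{(b)} The right ends of the top level have total multiplicity at most two. If it equals two, they belong to one simple component of area $2\eta$. This is either an embedded plane with a double end or a cylinder with two simple ends.
\end{lemma}
\begin{proof}
(a) On such a component $\theta_2$ is real valued and converges at the punctures. If $c$ is not one of its limits, the preimage of the line $\theta_2=c$ under $(p_2,\theta_2)$ is compact. The degree along this line is constant, and it vanishes for large $p_2$. So the map is not open, and is therefore constant.

(b) Let $u$ be the simple curve underlying a top component. Let $k$ be the total multiplicity of its left ends minus that of its right ends. Capping with meridian disks gives $j$ times the fiber class for some $j\in\Z$. Thus $u$ has area $kB+j$, and its Chern number relative to the frame $(\partial_{\theta_1},\partial_{\theta_2})$ is $k+2j$. We claim that
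\begin{equation}\label{adjunction}
k+2j\le\chi(u),
\end{equation}
that the difference is at least two unless $u$ is embedded, and that equality forces all ends to be simple.

Extend $\partial_{\theta_2}$ from a neighborhood of $\mathcal L$ to a vector field on $X$, and let $u_t$ be the image of $u$ under its flow. For small $t>0$ the boundary circles of $u$ and $u_t$ are disjoint. We first show that $u\cdot u_t=0$.

It suffices to treat one lift of each curve to the universal cover $S^2\times\mathbb H^2$, where $\mathcal L$ lifts to a union of cylinders. Give each cylinder a forward direction, the same for cylinders that follow the same geodesic of $\mathbb H^2$. Close $u_t$ up to a cycle $Y$ as follows. To each boundary circle attach a long annulus running forward in its cylinder, and then a multiple of a meridian disk translated far forward by the deck group. Near the cylinders, push $Y$ slightly in the $p_2$-direction. Since all ends approach along the $p_1$-axis, we have $u\cdot Y=u\cdot u_t$, and $Y$ misses the backward half-cylinders issuing from the boundary circles of $u$. The second homology of the complement of these circles is generated by a distant fiber and by their linking spheres, to which the half-cylinders are dual. So $Y$ is homologous there to a multiple of a distant fiber, and $u\cdot Y=0$.

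Now truncate $u$ at a small generic level $\|p\|=r$. As in the adjunction formula, for $0<t<t_1$ the compact part contributes $k+2j-\chi(u)+2s$ to $u\cdot u_t$, where $s\ge0$ vanishes only if that part is embedded. In the ends both curves are holomorphic, so all remaining intersections are positive. This proves \eqref{adjunction} and the claim about embeddedness. In the case of equality, each end is disjoint from its translates by all $t<t_1$. A slice far along the end has $\theta_2$-diameter less than $t_1$, so it projects injectively to the annulus with coordinates $(\theta_1,\arg p)$. It therefore winds only once.

If $j<0$, positivity of area gives $k\ge1-2j\ge3$. Then \eqref{adjunction} is an equality and $u$ is a plane with a simple end, which contradicts $k\ge3$. If $j=0$, then $u$ is a plane of area $B$ with a simple left end. The numbers $j$ add up to $1$ with multiplicity, so there is exactly one further component, and it is simple with $j=1$. Since the areas add up to $1$ and $3B>1$, it has $k\in\{0,-1,-2\}$. By \eqref{adjunction} it is respectively a closed sphere, a plane with a simple end, or one of the two curves in the statement.
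\end{proof}

Put $Z=\{|\re\zeta|\le2\}$ and $W=\{|\re w|<1\}$. For $w\in W$, the \emph{sheet} of $w$ is the component through $(0,w)$ of the intersection of a fiber with $U\cap\{|p_1|\le2\rho\}$. By Lemma \ref{limit}(a), its diameter in the $w$-coordinate tends to zero with $\rho$, uniformly in $w$ and $J\in\mathcal J_\rho$. So for small $\rho$ it is a branched cover of $Z$. Call $w$ \emph{good} if its sheet has degree one, and \emph{bad} otherwise. Being good is an open condition on $(w,J)$.

\begin{lemma}\label{countable}
Let $\rho_n\to0$ and $J_n\in\mathcal J_{\rho_n}$. Along a subsequence, the sets of bad points accumulate only on a countable compact subset of $\overline W$.
\end{lemma}
\begin{proof}
Consider first a sequence of bad sheets whose fibers converge. Fix a small $r$, and let $Q$ be the component of the fiber in $U\cap\{\|p\|\le r\}$ that contains the sheet. By positivity of intersections with $\{\zeta=0\}$, the right boundary of $Q$ has total degree at least two. Lemma \ref{limit}(b) applies. The cylinder is excluded, since attaching both its ends to $Q$ would create a handle. So the right boundary of $Q$ is one circle of degree two, close to the end of an embedded plane $P$. By the maximum principle $Q\cap\{p_1\ge2\rho\}$ is connected. Its boundary at $p_1=2\rho$ is the right boundary of the sheet, and by planarity this is also one circle of degree two. (Increase the level $2\rho$ slightly if it is not regular.)

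It follows that in the double cover of the $\theta_1$-circle, $Q\cap\{2\rho\le p_1\le r/2\}$ lifts to two disjoint annuli $Q_1,Q_2$ of degree one. At $p_1=r/2$ they are graphs over $\theta_1$. The difference of their $(p_2,\theta_2)$-coordinates changes sign under the deck transformation, so its winding number $\operatorname{lk}(Q_1,Q_2)$ is odd.

Pass to a subsequence along which the sets of pairs (bad point, its fiber) converge in the Hausdorff sense, where fibers are regarded as compact subsets of $X$. Each limit pair is then a limit along the entire subsequence. It determines its plane $P$, as the component of area $2\eta$.

Suppose that uncountably many points $w$ occur in limit pairs. We can use the same rational $r$ for uncountably many of them. By separability of the space of loops, there are two of them, $w\ne w'$, such that the slices of $P$ and $P'$ at $p_1=r/2$ are much closer to each other than the two strands of $P$ are. Take corresponding surfaces $Q,Q'$ for the same large $n$, and label the lifts so that $Q'_2$ is close to $Q_2$ on this slice. Then $\operatorname{lk}(Q_1,Q'_2)=\operatorname{lk}(Q_1,Q_2)$ is odd at $p_1=r/2$. At $p_1=2\rho$ it is zero, because the sheets lie near the distinct points $w$ and $w'$. Hence $Q_1$ meets $Q'_2$. This is impossible, since $Q$ and $Q'$ are distinct pieces of leaves of a foliation.
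\end{proof}

\subsection{Tracks from sheets}
For good $w$, write the sheet as a graph $\zeta\mapsto F(\zeta,w)$ with $F(0,w)=w$, and put
\[
m(w)=\sup_{|\re\zeta|\le1}\|D_wF(\zeta,w)\|\ge1 .
\]

\begin{lemma}\label{length}
The integral of $m^2$ over the good set is bounded by an absolute constant.
\end{lemma}
\begin{proof}
Each $F(\zeta,\cdot)$ is an orientation preserving embedding of the good set in $\{|\re w|<2\}$, so the integral of its Jacobian is at most $4$. The ratio $F_{\bar w}/F_w$ is holomorphic in $\zeta$, has modulus less than one, and vanishes at $\zeta=0$. By the Schwarz--Pick lemma its modulus is uniformly less than one on $\{|\re\zeta|\le\frac32\}$. On this set $\|D_wF\|^2$ is therefore at most a constant times the Jacobian. Now apply the mean value inequality in $\zeta$ to $F_w$ and $F_{\bar w}$, and integrate over $w$.
\end{proof}

The derivative $\partial_\zeta F$ tends to zero with $\rho$ on $\{|\re\zeta|\le1\}$. So each good sheet contains a unique circle $\re\zeta=r(w)$ on which $\lambda$ has integral zero. Here $r(w)$ is small and $|dr|=O(m)$. This circle bounds a disk $D_w$ in its fiber, on the side of decreasing $p_1$. The area of $D_w$ is congruent to $B$ modulo $1$, so it equals $B$. Disjoint circles in a fiber bound disjoint disks of area $B$. Hence the disks $D_w$ satisfy the crossing condition.

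\emph{Mark} the point $\theta_1=0$ on each circle. Along a path of good points, the motion of the circles relative to parallel transport has $\partial_{\theta_1}h_t=\pm\omega(\partial_t,\partial_{\theta_1})=O(\rho\,m\,|\dot w|)$. Normalize $h_t$ to vanish at the marked point. There is then an absolute constant $c_1$ with the following property. If a path of good points satisfies
\[
c_1\rho\int m\,|dw|<\delta,
\]
then its disks are $\delta$-parallel, and $|\int\lambda|\le\delta$ along its marked points. We call such a path \emph{controlled}. A controlled circle $\{\re w=y\}$ projects to an immersed curve in $\Sigma$. Its lift to $C$ homotopic to $\gamma_0$ is a track, after an arbitrarily small perturbation into general position.

\begin{lemma}\label{circle}
For all sufficiently small $\rho$, every $J\in\mathcal J_\rho$ has a controlled circle.
\end{lemma}
\begin{proof}
Otherwise take a sequence of counterexamples with $\rho_n\to0$. By Lemma \ref{countable}, along a subsequence a fixed strip $\{y_1\le\re w\le y_2\}$ is good. By Lemma \ref{length} it contains circles on which $\int m\,|dw|$ is bounded independently of $n$. These are controlled for large $n$.
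\end{proof}

\section{Proof of the main theorem}\label{proof}
Throughout this section $\rho$ is small in terms of $\delta$. Being controlled is an open condition, and the good set maps to $\Sigma$ by a local diffeomorphism. We therefore put curves and one-parameter families of curves in general position without further comment.

\begin{lemma}\label{switch}
Let $\gamma,\gamma'$ be the tracks of two disjoint controlled circles for the same $J\in\mathcal J_\rho$. If $\gamma$ is tight, then $\gamma'$ is tight, the strip between the circles is good, and $|\Phi(\gamma')-\Phi(\gamma)|\le4\delta$.
\end{lemma}
\begin{proof}
By Proposition \ref{compare}, $\gamma'$ is tight and the tracks bound an annulus $A$. For each $\zeta\in Z$, the sheets of the two circles bound an annulus $S_\zeta$ in the holomorphic cylinder with first coordinate $\zeta$. Lift the projection of $S_\zeta$ to the annular cover of $C$ determined by $\gamma$. This map is open with positive local degrees, and it has degree one over $A$ and zero elsewhere. So it is an embedding onto $A$. Every sheet between the circles thus meets $S_\zeta$ once, and the strip is good.

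By Lemma \ref{length} and the Cauchy--Schwarz inequality, a controlled segment cuts the strip into a rectangle. For the same reason, every subrectangle can be cut by a controlled segment across the middle third of its longer side. The required smallness of $\rho$ does not depend on the subrectangle. Repeat this until all pieces $R$ are so small that their sweeping Hamiltonians give $|\kappa(R)|\le\delta$.

We prove $|\wt(R)|\le4\delta$ for every rectangle of the subdivision, starting from the smallest. The marked points form a section over $R$ of Maslov index zero, whose area is at most $4\delta$ in absolute value by Stokes' theorem. By Lemma \ref{congruence} it is enough to show that $\wt(R)$ is defined and $|\wt(R)|<\eta$. For the smallest pieces $|\wt(R)|\le9\delta$. If $R=R_1\cup R_2$ and the claim holds for the $R_i$, then $|\kappa(R_i)|\le8\delta$ by \eqref{lower}. So $\wt(R)$ is defined by \eqref{cut}, and $|\wt(R)|\le8\delta$ by additivity. This completes the induction. The last assertion of Proposition \ref{compare} now gives the lemma.
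\end{proof}

\begin{proposition}\label{invariance}
For $J^*_\rho$, the track $\gamma$ of a controlled circle is tight, and $|\Phi(\gamma)-a|\le\delta$.
\end{proposition}
\begin{proof}
By Lemma \ref{circle}, the path $\mathcal J_\rho$ splits into finitely many intervals, on each of which one circle is controlled. At the start the ruling is the flat one, and we can use the circle $\re w=0$. Its track is $\gamma_0$ with the northern disks, and $\kappa(\Pi)=T^{\operatorname{area}(\Pi)}$ for every face. So this track is tight and $\Phi=a$.

Tightness persists along each interval by Proposition \ref{deform}, and at each change of circle by Lemma \ref{switch}. Carry along a section $z$ over the left side of the track, with boundary at the marked points. At a change of circle, extend or shorten it by the marked section over the strip. Retracting $\partial z$ to $L$ gives a class in $H_2(X,L)$, and both this class and $\mu(z)$ stay constant. By Lemma \ref{congruence},
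\[
\Phi\equiv a+\int_{\partial z}\lambda\pmod{2\eta}
\]
throughout. Both sides are continuous on each interval, and jump by at most $4\delta$ between intervals. They agree at the start, so they are always equal.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We continue to assume that $L\cap L'=\emptyset$. Choose a function $\chi$ supported in $U'$ and equal to $1$ where $\|p\|\le r_0/2$, and put
\[
\omega_t=\omega+t\,d(\chi\,d\theta_2).
\]
On the support of $d\chi$ the structure $J^*_\rho$ does not depend on $\rho$. So there is $t_0>0$, independent of $\rho$, such that $\omega_t$ tames $J^*_\rho$ for $|t|\le t_0$. Fix $\delta<\min(\eta/100,\,t_0/4)$, and then take $\rho$ small.

Proposition \ref{invariance} gives a tight track $\gamma$ near $L$ for the ruling of $J^*_\rho$. The same argument applies to $L'$, along a path that starts from the image of the flat ruling under $\phi$ and also ends at $J^*_\rho$. Since $\phi$ is homotopic to the identity, it gives a tight track $\gamma'$ near $L'$. Both $\Phi(\gamma)$ and $\Phi(\gamma')$ are within $\delta$ of $a$. The tracks are compatible because $U$ and $U'$ are disjoint.

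They remain tracks for $\omega_t$. Indeed, $\omega_t=\omega$ near their circles, and the areas of their disks are unchanged because $\chi\,d\theta_2$ has integral zero on each circle. By Proposition \ref{deform} the tracks stay tight and $\Phi$ is continuous in $t$. By Lemma \ref{congruence}, $\Phi$ changes by $t\int_{\partial z}\chi\,d\theta_2$, which is $0$ for $\gamma$ and $t$ for $\gamma'$. Thus, for the form $\omega_t$,
\[
|\Phi(\gamma')-\Phi(\gamma)-t|\le2\delta .
\]
The curves themselves do not depend on $t$. By Proposition \ref{compare}, either $\Phi(\gamma')-\Phi(\gamma)\ge-2\delta$ for all $|t|\le t_0$, or $\Phi(\gamma')-\Phi(\gamma)\le2\delta$ for all $|t|\le t_0$. Taking $t=-t_0$ in the first case and $t=t_0$ in the second gives $t_0\le4\delta$, a contradiction.
\end{proof}

\section{Applications}\label{applications}
We now prove Theorem \ref{open}.

\subsection{An open set of non-displaceable tori}
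Take standard generators $a_1,b_1,\dots,a_g,b_g$ of $\pi_1(\Sigma)$. Send $a_1$ to a half turn about a horizontal axis, send $b_1$ either to the identity or to the half turn about the vertical axis, and send the other generators to the identity. The two choices give the trivial and the non-trivial sphere bundle, with fiber area $1$ and volume $V$. By Lalonde--McDuff \cite{LM}, a symplectic sphere bundle over $\Sigma$ is determined up to symplectomorphism by its topological type, fiber area and volume. So every manifold in Theorem \ref{open} is a flat ruled surface.

By Lemma \ref{curve}, some open annulus in $C$ is foliated by admissible curves $\gamma_y$, $0<y<1$. The tori
\[
L(\gamma_y,\eta),\qquad 0<y<1,\quad 0<\eta<10^{-7}/g,
\]
are pairwise disjoint and fill an open set, because the bundle of open northern hemispheres over $C$ embeds in $X$. Each of them is non-displaceable by Theorem \ref{main}.

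\subsection{The disk potential}
Give $X$ its locally product complex structure. A holomorphic disk with boundary on $L$ lifts to $S^2\times\mathbb H^2$, with boundary on the product of a circle and a properly embedded line. Its projection to $\mathbb H^2$ has degree zero, so it is constant. Thus all disks lie in fibers, and they are regular. If $y$ is the holonomy of a local system along the meridian, the disk potential is
\[
\mathcal W_L=T^By+T^{1-B}y^{-1}.
\]
Since $B<1-B$, the derivative $y\,\partial_y\mathcal W_L$ has valuation $B$ for every $y$ of valuation zero. The unit is therefore exact over the Novikov field, and the Floer cohomology of $L$ vanishes for every such local system and every ground field. This completes the proof of Theorem \ref{open}.

\end{document}
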